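\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\def\Ex{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\er{{\mathbb R}}
\def\ind{{\mathbf 1}}
\def\Var{{\rm Var}}
\def\tr{{\rm tr}\,}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\title{The Paouris inequality for Lipschitz functions of unconditional and exchangeable log-concave vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for an unconditional or exchangeable log-concave vector and every $p$, the $L_p$-deviation of
a $1$-Lipschitz function is, up to a universal constant, largest for a linear function. For these vectors this
settles the Euclidean case of the optimal concentration conjecture of Lata{\l}a and Wojtaszczyk. The same holds
under any finite reflection symmetry with at most a line of fixed points. For these classes the
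Kannan--Lov\'asz--Simonovits bound and the logarithmic Sobolev inequality for subgaussian vectors are special
cases, and neither is used in the proof. For arbitrary log-concave vectors we reduce the estimate to a lower bound
for Dirichlet eigenvalues of small sets.
\end{abstract}

\section{Introduction and Main Results}

Let $X$ be a \emph{log-concave} random vector in $\er^n$, so that its law $\mu$ has, on the affine hull of its
support, a density $e^{-V}$ with $V$ convex. The fluctuations of linear functions of $X$ are measured by
\[
\sigma_X(p):=\sup_{|t|=1}\big(\Ex|\langle t,X-\Ex X\rangle|^p\big)^{1/p},\quad p\geq 1.
\]
Paouris \cite{Pa} discovered that this quantity also governs the Euclidean norm. In the form given in \cite{ALLOPT}
his inequality reads $(\Ex|X|^p)^{1/p}\leq C(\Ex|X|+\sigma_X(p))$. Lata{\l}a \cite{La} modified it so as to cover
$l_r$-norms, order statistics and maxima of norms of coordinate projections of isotropic vectors. The comparison of
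weak and strong moments for all norms, which is discussed there as a conjecture, was recently established by
Zhang \cite{Zh}.

Behind these results stands a conjecture of Lata{\l}a and Wojtaszczyk \cite{LW}. It says that for a symmetric
log-concave measure $\mu$, a Borel set $A$ and $p\geq 2$,
\begin{equation}
\label{eq:LW}
\mu(A+C{\cal Z}_p)\geq \min\{1/2,e^p\mu(A)\},
\end{equation}
where ${\cal Z}_p$ is the convex body with the support function $t\mapsto(\Ex|\langle t,X\rangle|^p)^{1/p}$.
They verified it for product measures and for uniform measures on $l_r$-balls. The circumradius of ${\cal Z}_p$ is
$\sigma_X(p)$, so in the Euclidean metric the conjecture predicts that
\begin{equation}
\label{eq:main}
\big(\Ex|F(X)-\Ex F(X)|^p\big)^{1/p}\leq C\sigma_X(p)\quad\mbox{ for every $1$-Lipschitz }F\colon\er^n\to\er.
\end{equation}

By a theorem of E.~Milman \cite{Mi1}, the case $p=2$ of \eqref{eq:main} is equivalent to the
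Kannan--Lov\'asz--Simonovits (KLS) conjecture. That conjecture was proved in 2026, first for unconditional vectors by
Mikulincer and Zadik \cite{MZ}, and then in general by Bizeul, Klartag and Lehec \cite{BKL}, by Balasubramanian and
Kasiviswanathan \cite{BK}, and by Song and Zhang (see the account in \cite{BK}). A dimension-free logarithmic Sobolev
inequality for subgaussian log-concave vectors, conjectured by Bizeul, was obtained in \cite{OA}. These two theorems
bound the left-hand side of \eqref{eq:main} by
\begin{equation}
\label{eq:known}
Cp\,\sigma_X(2)\quad\mbox{ and }\quad C\sqrt p\,\sup_{q\geq 2}\frac{\sigma_X(q)}{\sqrt q},
\end{equation}
respectively. They give \eqref{eq:main} when $\sigma_X(p)$ grows like $p$ or like $\sqrt p$, but not for intermediate
or irregular growth.

We prove \eqref{eq:main}, with no condition on $\sigma_X$, for vectors with reflection symmetries. Let $d(X)$ be the
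least $d$ such that $\mu$ is invariant under a finite group which is generated by orthogonal reflections and has a
$d$-dimensional space of fixed points. Thus $d(X)=0$ if $X$ is \emph{unconditional} (invariant under changes of signs
of coordinates) or has the symmetries of a regular simplex, and $d(X)\leq 1$ if $X$ is \emph{exchangeable} (invariant
under permutations of coordinates).

\begin{thm}
\label{thm:main}
Let $X$ be a log-concave vector in $\er^n$ with law $\mu$ and let $p\geq\max\{2,d(X)\}$. Then for every
$1$-Lipschitz function $F$,
\[
\big(\Ex|F(X)-\Ex F(X)|^p\big)^{1/p}\leq C_1\sigma_X(p),
\]
and for every Borel set $A$,
\[
\mu\big(A+C_1\sigma_X(p)B_2^n\big)\geq\min\{1-e^{-p},e^p\mu(A)\}.
\]
In particular, if $X$ is unconditional or exchangeable, both estimates hold for all $p\geq 2$.
\end{thm}

Linear functions show that the moment estimate is optimal, up to the value of $C_1$, for each single $X$ and $p$.
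The theorem applies to $|x|$, to the $l_r$-norms with $r\geq 2$, to maxima of norms of coordinate projections and to
order statistics. So for the quantities studied in \cite{La} it gives two-sided bounds around the mean. If $X$ is
unconditional, then so are its images under diagonal maps. Hence the ball $\sigma_X(p)B_2^n$ may be replaced by any
unconditional ellipsoid containing ${\cal Z}_p$.

Theorem \ref{thm:main} has an isoperimetric form. Below $\mu^+(A)$ is the Minkowski boundary measure of $A$.

\begin{cor}
\label{cor:iso}
Let $X$ be a log-concave vector with a density and with $d(X)\leq 1$. If $A$ is a Borel set and
$v:=\min\{\mu(A),1-\mu(A)\}>0$, then
\[
\mu^+(A)\geq \frac{v\log(1/v)}{C\sigma_X(2+\log(1/v))}.
\]
\end{cor}

For example, if $\sigma_X(p)\leq bp^{1/\alpha}$ for some $\alpha\geq 1$ and all $p\geq 2$, then
$\mu^+(A)\geq (Cb)^{-1}v\log^{1-1/\alpha}(1/v)$. For $\alpha=1$ this is the KLS bound. For $\alpha=2$ it is the
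Gaussian isoperimetric inequality, which implies the logarithmic Sobolev inequality. The cases $1<\alpha<2$ do not
follow from \eqref{eq:known}.

The proof has two independent parts, which meet at the smallest Dirichlet eigenvalue of sets of measure $e^{-p}$. For
a vector with a density let
\[
\omega_X(p)^2:=\inf\frac{\int|\nabla u|^2d\mu}{\int u^2d\mu},
\]
where the infimum runs over bounded Lipschitz functions $u$ with $0<\mu(u\neq 0)\leq e^{-p}$. The first part needs
no symmetry.

\begin{thm}
\label{thm:general}
Let $X$ be any log-concave vector with a density, let $p\geq 2$ and $S:=\sigma_X(p)+p/\omega_X(p)$. Then both
estimates of Theorem \ref{thm:main} hold with $C_2S$ in place of $C_1\sigma_X(p)$.
\end{thm}

Note that Theorem \ref{thm:general} assumes nothing about the expansion of sets of measure larger than $e^{-p}$.

\begin{thm}
\label{thm:dirichlet}
For any log-concave vector $X$ with a density,
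\[
\omega_X(p)\geq\frac{p}{C_3\sigma_X(p)}\quad\mbox{ for }p\geq C_3(d(X)+1).
\]
\end{thm}

We do not prove \eqref{eq:main} for vectors without symmetries, and we do not prove the non-Euclidean statement
\eqref{eq:LW}. By Theorem \ref{thm:general}, the first of these would follow if $d(X)$ could be removed from
Theorem \ref{thm:dirichlet}.

Several of our tools have precedents. Theorem \ref{thm:dirichlet} is proved by studying an extremal function for a
variant of the inequalities of Beckner \cite{Be} and Lata{\l}a and Oleszkiewicz \cite{LO}. We test the inequality on
the derivatives of its own extremal function, as is done in \cite{OA} for the logarithmic Sobolev inequality.
Combining Bochner's formula with reflections is an idea of Klartag \cite{Kl}, extended to reflection groups by Barthe
and Cordero-Erausquin \cite{BC}. Their spectral gap bounds lose logarithms of the dimension, because sections of $\mu$
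by lines are occasionally long. The new point is that a function living on such rare sections would beat the extremal
one. In the proof of Theorem \ref{thm:general} we use mutual information along a displacement interpolation, a
combination which appears, in a different way, in \cite{Zh}.

\medskip

Section 2 collects the facts we need and contains the proof of Theorem \ref{thm:general}. Section 3 is devoted to
Theorem \ref{thm:dirichlet} and ends with the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:iso}.

{\bf Notation.} The symbol $\|\cdot\|_s$ stands for the $L_s$-norm of a random variable, or of a function with respect
to $\mu$. We put $A_t:=A+tB_2^n$, and $P_E$ is the orthogonal projection onto a subspace $E$. Relative entropy, mutual
information and the Wasserstein distances are denoted by $D(\cdot\|\cdot)$, $I(\cdot\,;\cdot)$ and $W_a$. Universal
constants are called $C$ when their value may change from line to line, and $C_1,C_2,\ldots$ when it may not.

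\section{Proof of Theorem \ref{thm:general}}

All our statements are invariant under the passage from $X$ to $X-\Ex X$. We therefore assume that $X$ is centered
and has a density, and we write $\sigma=\sigma_X$, $\omega=\omega_X$. Moments of centered log-concave variables grow at
most linearly (see \cite[Section 2]{La}), so
\begin{equation}
\label{eq:growth}
\sigma(q)\leq 2\frac qp\sigma(p)\quad\mbox{ for }q\geq p\geq 2.
\end{equation}

We need two consequences of displacement convexity.

\smallskip
(T1) \emph{Any probability measures $\nu_0,\nu_1\leq K\mu$ have a coupling $(Y_0,Y_1)$ which minimizes $\Ex|Y_1-Y_0|$
and for which the law of $(1-t)Y_0+tY_1$ is at most $K\mu$ for all $t\in[0,1]$.}

Indeed, for $a,m>1$ the functional $\nu\mapsto\int(d\nu/d\mu)^md\mu$ is convex along $W_a$-geodesics
\cite[Section 9.4]{AGS}. Letting $m\to\infty$ gives the claim for the cost $|x-y|^a$. It remains to take a weak limit
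of the couplings as $a\to 1$.

\smallskip
(T2) \emph{Let $\mu$ be supported on a convex body, let $\nu=h\mu$ with $h$ of class $C^1$ and of finite Fisher
information, and let $(Y,Y')$ be a $W_2$-optimal coupling of probability measures $\nu$ and $\nu'$. Then}
\[
D(\nu\|\mu)-D(\nu'\|\mu)\leq \Ex\langle\nabla\log h(Y),Y-Y'\rangle .
\]
This is the tangent inequality for the relative entropy, see \cite[Sections 10.1 and 10.4]{AGS}.

\smallskip
The first lemma is the classical argument of Gromov and V.~Milman \cite{GM}. We may assume that $\omega(p)>0$.

\begin{lem}
\label{lem:GM}
For $p\geq 2$, $t=3p/\omega(p)$ and any closed set $B$ we have $\mu(B_t)\geq\min\{e^{-p},e^p\mu(B)\}$.
\end{lem}

\begin{proof}
Let $s=2/\omega(p)$. If $\mu(B_s)\leq e^{-p}$, the test function $(1-{\rm dist}(x,B)/s)_+$ shows that
$\mu(B_s\setminus B)\geq 4\mu(B)$. Repeat this $\lceil p\rceil$ times.
\end{proof}

For a probability measure $\nu=h\mu$ put $H(\nu):=(\int\log_+^2h\,d\nu)^{1/2}$.

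\begin{lem}
\label{lem:H}
Let $p\geq 2$ and let $\nu$ be a probability measure with $H(\nu)<\infty$.

i) If $\dim E\leq 3p$, then $(\int|P_Ex|^2d\nu)^{1/2}\leq C\sigma(p)(1+H(\nu)/p)$.

ii) Let $t>0$ and $0<a<1$ be such that $\mu(B_t)\geq\min\{a,e^p\mu(B)\}$ for all closed sets $B$. Then there is a
probability measure $\nu'\leq\mu/a$ with $W_2(\nu,\nu')\leq Ct(1+H(\nu)/p)$.
\end{lem}

\begin{proof}
Suppose first that $\nu\leq e^{kp}\mu$ for an integer $k\geq 1$. The unit sphere of $E$ has a $1/2$-net with at most
$5^{3p}$ points. Hence, by \eqref{eq:growth},
\[
\Big(\int|P_Ex|^2d\nu\Big)^{1/2}\leq e\big\||P_EX|\big\|_{kp}\leq 2e5^3\sigma(kp)\leq Ck\sigma(p).
\]
In the setting of ii), iteration gives $\mu(B_{kt})\geq\min\{a,e^{kp}\mu(B)\}\geq a\nu(B)$ for closed $B$. Apply
Strassen's marriage theorem \cite{St} to the measures $a\nu+(1-a)\delta_*$ and $\mu$, where $*$ is an extra point
that may be matched with any point. We obtain a coupling $(Y,Y')$ of $\nu$ and some $\nu'\leq\mu/a$ with
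$|Y-Y'|\leq kt$.

In general let $\nu=h\mu$, $N:=\lceil p^{-1}\log_+h\rceil$ and $\pi_j:=\nu(N=j)$. If $\pi_j>0$, then
$\nu(\cdot\,|N=j)\leq e^{k_jp}\mu$ with $k_j:=1+j+\lceil\log(1/\pi_j)\rceil$. For each $j$ either
$\log(1/\pi_j)\leq j$ or $\pi_j\log^2(1/\pi_j)\leq Ce^{-j/2}$. So $\sum_j\pi_jk_j^2\leq C(1+H(\nu)/p)^2$, and both
claims follow by averaging over $j$.
\end{proof}

The next proposition is the main step. We transport one set to the other and show that, if they are far apart, the
direction of the transport can be guessed from $Cp$ units of information. This reduces the problem to linear
functions.

\begin{prop}
\label{prop:dist}
If $p\geq 2$ and $\mu(A),\mu(B)\geq e^{-p}$, then
\[
{\rm dist}(A,B)\leq C\Big(\sigma(p)+\frac{p}{\omega(p)}\Big).
\]
\end{prop}

\begin{proof}
Assume that $\Delta:={\rm dist}(A,B)>0$. Let $(Y_0,Y_1)$ be the coupling of $\mu(\cdot\,|A)$ and $\mu(\cdot\,|B)$
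given by (T1). Put
\[
v:=Y_1-Y_0,\qquad \xi:=v/|v|,\qquad Z:=Y_0+Tv,\qquad L:=4\sqrt p\,\xi+G'.
\]
Here $T$ is uniform on $[0,1]$, $G$ and $G'$ are standard Gaussian vectors, and $T,G,G',(Y_0,Y_1)$ are independent.
Then $|v|\geq\Delta$, and the laws of $Y_0$, $Y_1$ and $Z$ are at most $e^p\mu$.

\smallskip
\emph{Step 1: conditioning on $L$.} Let $Y$ be one of $Y_0,Y_1,Z$ and let $\bar L$ be any function of $L$. Let $R$ be
the density of the law of $(\bar L,Y)$ with respect to the product of its marginals. The variables $Y$ and $L$ are
conditionally independent given $\xi$. So the data processing inequality for the $\chi^2$-divergence, followed by its
convexity, gives
\[
\Ex R(\bar L,Y)\leq \Ex\exp(16p|\xi-\xi'|^2)\leq e^{64p},
\]
where $\xi'$ is an independent copy of $\xi$. The conditional law $\nu_{\bar L}$ of $Y$ given $\bar L$ has density at
most $e^pR(\bar L,\cdot)$ with respect to $\mu$. By Markov's inequality,
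\begin{equation}
\label{eq:Hcond}
\Ex H(\nu_{\bar L})^2\leq Cp^2.
\end{equation}

\smallskip
\emph{Step 2: a noisy copy of $Z$ says little about $L$.} Let $\bar L$ take finitely many values. Apply Lemmas
\ref{lem:GM} and \ref{lem:H} ii) conditionally on $\bar L$, and use \eqref{eq:Hcond}. We get a vector $\tilde Z$
whose conditional laws given $\bar L$ are at most $e^p\mu$ and such that $\Ex|Z-\tilde Z|^2\leq C_4p^2/\omega(p)^2$.
We may take $(\bar L,Z,\tilde Z)$ independent of $G$. Put
\[
s:=C_4p/\omega(p)^2,\qquad Z':=Z+\sqrt sG.
\]
By the chain rule and the capacity bound for a Gaussian channel,
\[
I(\bar L;Z')\leq I(\bar L;\tilde Z)+I(Z;Z'\,|\,\tilde Z)\leq p+\frac{\Ex|Z-\tilde Z|^2}{2s}\leq 2p.
\]
Taking the supremum over $\bar L$ we obtain $I(L;Z')\leq 2p$.

\smallskip
\emph{Step 3: $Z'$ nearly determines $\xi$.} By the Kantorovich duality there is a $1$-Lipschitz function $F$ with
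$\Ex|v|=\Ex F(Y_1)-\Ex F(Y_0)$. As in \cite{KP}, consider
\[
F_s(y):=\Ex\big(F(X)\,\big|\,X+\sqrt sG=y\big).
\]
The conditional law of $X$ is proportional to $e^{-|x-y|^2/(2s)}\mu(dx)$. By the Bakry--\'Emery criterion \cite{BGL},
it has the Poincar\'e and concentration properties of a Gaussian measure with variance $s$. Since $s\nabla F_s$ is the
conditional covariance of $F(X)$ and $X$, it follows that $|\nabla F_s|\leq 1$. It also follows that
\[
\Ex\exp\big(a(F(X)-F_s(X+\sqrt sG))\big)\leq e^{a^2s/2}\quad\mbox{ for }a\in\er.
\]
Replacing $X$ by $Y_j$ costs a factor $e^p$. So Jensen's inequality and optimization in $a$ give
$|\Ex F(Y_j)-\Ex F_s(Y_j+\sqrt sG)|\leq\sqrt{2sp}$. Therefore
\[
\Ex|v|-2\sqrt{2sp}\leq \Ex\big(F_s(Y_1+\sqrt sG)-F_s(Y_0+\sqrt sG)\big)=\Ex|v|\langle\xi,\nabla F_s(Z')\rangle .
\]
As $|v|\geq\Delta$ and $|\nabla F_s|\leq 1$, we arrive at
\[
\Ex|\xi-\nabla F_s(Z')|^2\leq 2\Ex\big(1-\langle\xi,\nabla F_s(Z')\rangle\big)\leq\frac{4\sqrt{2sp}}{\Delta}.
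\]
If the last quantity exceeds $1/4$, then $\Delta\leq Cp/\omega(p)$ and we are done. So assume that it is at most $1/4$.

\smallskip
\emph{Step 4: conclusion.} Steps 2 and 3 yield
\[
I(L;\xi)\leq I(L;Z')+I(L;\xi\,|\,Z')\leq 2p+8p\,\Ex|\xi-\nabla F_s(Z')|^2\leq 4p.
\]
On the other hand, the formula of Guo, Shamai and Verd\'u \cite{GSV} says that
$I(L;\xi)=\frac12\int_0^{16p}m(t)dt$, where $m(t):=\Ex|\xi-\Ex(\xi|\sqrt t\xi+G')|^2$ is nonincreasing. With
$\hat\xi:=\Ex(\xi|L)$ this gives $I(L;\xi)\geq 8p(1-\Ex|\hat\xi|^2)$. Hence
$\Ex\langle\hat\xi,\xi\rangle=\Ex|\hat\xi|^2\geq 1/2$ and
\[
\frac\Delta2\leq\Ex|\langle\hat\xi,v\rangle|\leq \Ex|\langle\hat\xi,Y_0\rangle|+\Ex|\langle\hat\xi,Y_1\rangle|
\leq C\sigma(p).
\]
In the last step we applied Lemma \ref{lem:H} i) conditionally on $L$, with $E$ spanned by $\hat\xi$, and used
\eqref{eq:Hcond} and $|\hat\xi|\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
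By inner regularity we may assume that $A$ is closed. Let $t=3p/\omega(p)$. By Lemma \ref{lem:GM} either
$\mu(A_t)\geq e^p\mu(A)$ or $\mu(A_t)\geq e^{-p}$. In the second case Proposition \ref{prop:dist} shows that the
complement of $A_{t+CS}$ has measure less than $e^{-p}$. Thus
\[
\mu(A_{CS})\geq\min\{1-e^{-p},e^p\mu(A)\}.
\]
Let $M$ be a median of $F(X)$. Since $1-e^{-p}>1/2$, iteration of the last inequality gives
$\Pr(|F(X)-M|>kCS)\leq 2e^{-kp}$ for $k=1,2,\ldots$. So $\|F(X)-\Ex F(X)\|_p\leq 2\|F(X)-M\|_p\leq CS$.
\end{proof}

\section{Estimates for Dirichlet eigenvalues of small sets}

Until further notice $\mu$ is centered and \emph{regular}. By this we mean that it has a density $e^{-V}$ on a
Euclidean ball $\Omega$, with $V$ convex and smooth on $\overline\Omega$. We write
${\cal L}u:=\Delta u-\langle\nabla V,\nabla u\rangle$.

For $p\geq 3$ let $r=r(p):=2p/(p+1)\in[3/2,2)$, so that $2/r=1+1/p$ and $2-r=r/p$. Let $\lambda(p)$ be the largest
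constant such that
\begin{equation}
\label{eq:beck}
\lambda(p)\big(\|w\|_2^2-2\|w\|_r^2\big)\leq\int|\nabla w|^2d\mu\quad\mbox{ for all }w\in H^1(\Omega).
\end{equation}
If $\mu(w\neq0)\leq e^{-p}$, then $\|w\|_r^2\leq e^{-1}\|w\|_2^2$ by H\"older's inequality. Hence
\begin{equation}
\label{eq:omegalambda}
\omega(p)^2\geq\lambda(p)/4.
\end{equation}

\begin{lem}
\label{lem:ext}
We have $\lambda(p)>0$ and $\lambda(p)\to\infty$ as $p\to\infty$. Equality in \eqref{eq:beck} holds for some
nonnegative $u\in C^2(\overline\Omega)$ with $\|u\|_r=1$. This function satisfies the Neumann boundary condition and
\begin{equation}
\label{eq:EL}
-{\cal L}u=\lambda(p)(u-2u^{r-1}).
\end{equation}
\end{lem}

\begin{proof}
Take a sequence with $\|w_k\|_2=1$ and $2\|w_k\|_r^2<1$ along which the quotient defining $\lambda(p)$ tends to its
infimum. It is bounded in $H^1$, so a subsequence converges weakly in $H^1$ and strongly in $L_2$ to some $u$ with
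$\int|\nabla u|^2d\mu\leq\lambda(p)(1-2\|u\|_r^2)$ and $2\|u\|_r^2\leq 1$. Such a $u$ is not constant. So
$\lambda(p)>0$ and $u$ is extremal. We replace $u$ by $|u|/\|u\|_r$. Then \eqref{eq:EL} is the Euler--Lagrange
equation. Its right-hand side is a locally H\"older function of $u$ of linear growth, so the $L_s$ and Schauder
estimates for the Neumann problem give $u\in C^2(\overline\Omega)$.

If $\lambda(p_k)$ were bounded for some $p_k\to\infty$, the same compactness would produce $w$ with $\|w\|_2=1$ and
$2\|w\|_s^2\leq 1$ for all $s<2$, which is impossible.
\end{proof}

Fix $p_*\geq p_0$, where $p_0\geq 16$ is a large universal constant. Let $\psi(p):=1-p^{-1/4}$. By Lemma
\ref{lem:ext} we may choose $p\in\{p_*,2p_*,4p_*,\ldots\}$ which minimizes $\lambda(p)/\psi(p)$. From now on we work
with this $p$, with $\lambda:=\lambda(p)$ and with the corresponding function $u$. Define the probability measure
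$\nu:=u^r\mu$, and on the set $\{u>0\}$ put
\[
f:=\log u^r,\qquad z:=u^{r-2}=e^{-f/p},\qquad \theta:=\nabla u/u .
\]
Finally, define $q$ by $\Ex_\nu z=e^{-q/p}$. We will use H\"older's inequality in the form
\begin{equation}
\label{eq:holder}
(\Ex_\nu|g|^r)^{2/r}\leq(\Ex_\nu|g|)^{2/p}(\Ex_\nu g^2)^{1-1/p}.
\end{equation}

The choice of $p$ forces $f$ to be of order $q$ on most of the mass of $\nu$.

\begin{lem}
\label{lem:level}
We have $\Ex_\nu|\theta|^2\leq 2\lambda$, $q\geq p\log 2$, $D(\nu\|\mu)\geq q$ and $H(\nu)\leq Cq$.
\end{lem}

\begin{proof}
Multiply \eqref{eq:EL} by $(u+\varepsilon)^{r-1}$, integrate by parts and let $\varepsilon\to0$. Since $\nabla u=0$
a.e.\ on $\{u=0\}$, we get
\begin{equation}
\label{eq:test}
-\int u^{r-1}{\cal L}u\,d\mu=(r-1)\Ex_\nu|\theta|^2=\lambda(1-2\Ex_\nu z).
\end{equation}
This gives the first two claims. Jensen's inequality gives $D(\nu\|\mu)=\Ex_\nu f\geq q$.

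Next we apply \eqref{eq:beck} to $u$ with $2p$ in place of $p$. We have $\int|\nabla u|^2d\mu\leq\lambda\|u\|_2^2$ and
$\|u\|_{r(2p)}^2\leq\|u\|_r\|u\|_2=\|u\|_2$. So by the choice of $p$,
\[
\frac{2}{\|u\|_2}\geq 1-\frac{\lambda(p)}{\lambda(2p)}\geq 1-\frac{\psi(p)}{\psi(2p)}\geq\frac{1}{7p^{1/4}}.
\]
Therefore
\begin{equation}
\label{eq:expf}
\frac1{\Ex_\nu z}\leq\Ex_\nu e^{f/p}=\|u\|_2^2\leq 196\sqrt p.
\end{equation}

Now use \eqref{eq:beck} for $w=u^{r/2}$, which belongs to $H^1$ because $\Ex_\nu|\theta|^2<\infty$. It reads
\[
\lambda\big(1-2(\Ex_\nu z^{r/2})^{2/r}\big)\leq\frac{r^2}4\Ex_\nu|\theta|^2 .
\]
Subtracting \eqref{eq:test} we obtain $\Ex_\nu z-(\Ex_\nu z^{r/2})^{2/r}\leq(1-r/2)^2\leq p^{-2}$. By
\eqref{eq:holder} for $g=\sqrt z$ and the inequality between means, the left-hand side is at least
$p^{-1}\Var_\nu(\sqrt z)$. Hence $\Var_\nu(\sqrt z)\leq 1/p\leq 196p^{-1/2}\Ex_\nu z$. If $p_0$ is large,
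Chebyshev's inequality gives $\nu(z\leq\frac14\Ex_\nu z)\leq Cp^{-1/2}$.

Outside this event $f\leq q+p\log4\leq 3q$. Moreover $\Ex_\nu f_+^4\leq C(p\log p)^4$ by \eqref{eq:expf}. So the
Cauchy--Schwarz inequality yields $H(\nu)^2\leq 9q^2+Cp^{7/4}\log^2p\leq Cq^2$.
\end{proof}

Let ${\cal W}$ be the space of Lipschitz functions $w$ on $\overline\Omega$ which vanish a.e.\ on $\{u=0\}$ and for
which $g:=w/u$ belongs to $L_2(\nu)$. It contains all directional derivatives of $u$. On ${\cal W}$ consider the
quadratic form
\[
Q(w):=\int\big(|\nabla w|^2-\lambda w^2\big)d\mu+2\lambda\Ex_\nu g^2 .
\]
Since $\|w\|_r^r=\Ex_\nu|g|^r$, inequality \eqref{eq:beck} says that
\begin{equation}
\label{eq:Q1}
Q(w)\geq 2\lambda\big(\Ex_\nu g^2-(\Ex_\nu|g|^r)^{2/r}\big).
\end{equation}
A second lower bound comes from \eqref{eq:EL}. For $\varepsilon>0$,
\begin{align*}
\int\Big|\nabla w-\frac{w\nabla u}{u+\varepsilon}\Big|^2d\mu
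&=\int\Big(|\nabla w|^2-\Big\langle\nabla u,\nabla\frac{w^2}{u+\varepsilon}\Big\rangle\Big)d\mu
\\
&=\int\Big(|\nabla w|^2-\lambda\frac{u-2u^{r-1}}{u+\varepsilon}w^2\Big)d\mu .
\end{align*}
We let $\varepsilon\to0$, using Fatou's lemma on the left and dominated convergence on the right. This gives
\begin{equation}
\label{eq:Q2}
Q(w)\geq\int_{\{u>0\}}|\nabla g|^2u^2d\mu .
\end{equation}

Let $R_e$ be the reflection in the hyperplane orthogonal to a unit vector $e$. The following lemma is the heart of
the proof. Estimate \eqref{eq:Q2} controls $g$ on typical lines parallel to $e$, while \eqref{eq:Q1} prevents $g$
from concentrating on the remaining ones.

\begin{lem}
\label{lem:key}
Let $1\leq K\leq p$ and $\delta:=(20Ke^K)^{-2}$. Suppose that $\mu$ is invariant under $R_e$ and that for some
$\ell>0$,
\begin{equation}
\label{eq:good}
\Ex_\nu\langle x,e\rangle^2\leq\delta\ell^2,\qquad \ell^2\Ex_\nu\langle\theta,e\rangle^2\leq\delta,\qquad
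\lambda\ell^2\Ex_\nu z\leq\delta p .
\end{equation}
Then every $w\in{\cal W}$ which vanishes on $e^\perp\cap\Omega$ satisfies
\[
Q(w)\geq\frac{K\lambda}p\Ex_\nu g^2 .
\]
\end{lem}

\begin{proof}
Write $x=y+te$ with $y\in e^\perp$. On each line parallel to $e$ the density of $\mu$ is even and log-concave in $t$.
So it is nonincreasing in $|t|$. Let $U$ be the set of $x\in\Omega$ such that $u(x)>0$ and
\[
|t|\leq\ell,\qquad z(x)\leq\delta^{-1/2}\Ex_\nu z,\qquad u^r\geq\tfrac12u^r(x)\ \mbox{ on the segment }[y,x].
\]
The first two conditions fail with $\nu$-probability at most $\delta$ and $\sqrt\delta$, respectively. If the third
one fails, then
\[
u^r(x)e^{-V(x)}\leq 2\int_{[y,x]}|\partial_eu^r|e^{-V}.
\]
Integrate this over $y$ and over $t\in[0,\ell]$ and $t\in[-\ell,0]$. It follows that the points with $|t|\leq\ell$
which violate the third condition have $\nu$-measure at most $2\ell r\Ex_\nu|\langle\theta,e\rangle|\leq4\sqrt\delta$.
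Thus $\nu(U^c)\leq 6\sqrt\delta$.

For $x\in U$ we have $g(y)=0$ and $u^2\geq u^2(x)/4$ on $[y,x]$. So by the Cauchy--Schwarz inequality
\[
g^2(x)u^2(x)e^{-V(x)}\leq 4\ell\int_{[y,x]}(\partial_eg)^2u^2e^{-V}.
\]
We integrate as before and use $\nu=zu^2\mu$, \eqref{eq:Q2} and \eqref{eq:good} to get
\[
\Ex_\nu g^2\ind_U\leq\delta^{-1/2}\,\Ex_\nu z\cdot4\ell^2Q(w)\leq4\sqrt\delta\,\frac p\lambda Q(w).
\]

Suppose now that $Q(w)<K\lambda p^{-1}\Ex_\nu g^2$. Then
\[
(\Ex_\nu|g|)^2\leq 2\Ex_\nu g^2\ind_U+2\nu(U^c)\Ex_\nu g^2\leq 20K\sqrt\delta\,\Ex_\nu g^2=e^{-K}\Ex_\nu g^2 .
\]
By \eqref{eq:Q1} and \eqref{eq:holder},
$Q(w)\geq2\lambda(1-e^{-K/p})\Ex_\nu g^2\geq K\lambda p^{-1}\Ex_\nu g^2$, which is a contradiction.
\end{proof}

The extremal function need not share the symmetries of $\mu$. However, it does share those to which Lemma
\ref{lem:key} applies.

\begin{lem}
\label{lem:sym}
If the assumptions of Lemma \ref{lem:key} hold with $K>4$, then $u\circ R_e=u$ and
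$Q(\partial_eu)\geq K\lambda p^{-1}\Ex_\nu\langle\theta,e\rangle^2$.
\end{lem}

\begin{proof}
The function $\tilde u:=u\circ R_e$ also solves \eqref{eq:EL}. The function $w:=(u-\tilde u)_+$ belongs to ${\cal W}$
and vanishes on $e^\perp$. Test the difference of the two equations on $w$. By the concavity of $t\mapsto t^{r-1}$,
\[
\int\big(|\nabla w|^2-\lambda w^2\big)d\mu=-2\lambda\int(u^{r-1}-\tilde u^{r-1})w\,d\mu\leq-2\lambda(r-1)\Ex_\nu g^2 .
\]
So $Q(w)\leq2\lambda(2-r)\Ex_\nu g^2\leq4\lambda p^{-1}\Ex_\nu g^2$, and Lemma \ref{lem:key} forces $w=0$. Thus
$u\leq\tilde u$, and composing with $R_e$ we get $u=\tilde u$. Consequently $\partial_eu$ vanishes on $e^\perp$, and
Lemma \ref{lem:key} applies to it.
\end{proof}

Convexity gives an estimate in the opposite direction.

\begin{lem}
\label{lem:bochner}
We have $\sum_{i=1}^nQ(\partial_iu)\leq 8\lambda^2/p$.
\end{lem}

\begin{proof}
Since $\Omega$ and $V$ are convex and $u$ satisfies the Neumann condition, the Bochner--Reilly formula (see \cite{KM})
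gives $\sum_i\int|\nabla\partial_iu|^2d\mu\leq\int({\cal L}u)^2d\mu$. This inequality extends from smooth functions to
the whole domain of the Neumann operator by density. By \eqref{eq:EL} and \eqref{eq:test},
\[
\int({\cal L}u)^2d\mu=-\lambda\int(u-2u^{r-1}){\cal L}u\,d\mu
=\lambda\int|\nabla u|^2d\mu-2\lambda(r-1)\Ex_\nu|\theta|^2 .
\]
Hence $\sum_iQ(\partial_iu)\leq2\lambda(2-r)\Ex_\nu|\theta|^2\leq8\lambda^2/p$.
\end{proof}

We also need a standard fact about root systems. For the coordinate reflections it is trivial.

\begin{lem}
\label{lem:roots}
Let $\Phi$ be a finite set of unit vectors such that $R_e\Phi=\Phi$ for all $e\in\Phi$. Then there are numbers $c_e>0$
with $\sum_{e\in\Phi}c_e\,e\otimes e=P_{{\rm span}\,\Phi}$.
\end{lem}

\begin{proof}
The matrix $M:=\sum_{e\in\Phi}e\otimes e$ commutes with each $R_e$, so $Me=m_ee$ with $m_e>0$. Multiplying the
definition of $M$ by the inverse of $M$ on ${\rm span}\,\Phi$, we see that $c_e=1/m_e$ works.
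\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dirichlet}]
Let $\Gamma$ be a reflection group as in the definition of $d:=d(X)$. Assume first that $\mu$ is regular. Take
$p_*\geq\max\{p_0,2d\}$ and keep the above notation; in particular $q\geq p\log 2\geq d$. We will choose universal
constants $K>4$, then $\varepsilon\in(0,1)$ and $p_0\geq K$, in such a way that the assumption
\begin{equation}
\label{eq:contra}
\sqrt\lambda\,\sigma(p)\leq\varepsilon p
\end{equation}
leads to a contradiction. The constants $C$ below do not depend on $K$ or $\varepsilon$. By \eqref{eq:growth} and
$q\geq p\log2$, inequality \eqref{eq:contra} implies
\begin{equation}
\label{eq:contraq}
\sqrt\lambda\,\sigma(q)\leq2\varepsilon q .
\end{equation}

We first show that $\theta$ essentially lies in a subspace of dimension at most $3q$. Let
$\Sigma:=\Ex_\nu\,x\otimes x$. By Lemmas \ref{lem:level} and \ref{lem:H} i), the sum of the $\min\{\lceil q\rceil,n\}$
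largest eigenvalues of $\Sigma$ is at most $q\tau$, where $\tau:=C_5\sigma(q)^2/q$. Hence
$\Sigma\leq\Sigma_1+\tau\,{\rm Id}$ for some $\Sigma_1\geq0$ with $\tr\Sigma_1\leq q\tau$.

Let $\Phi$ be the set of unit vectors $e$ with $R_e\in\Gamma$. Its span has codimension $d$. Put
\[
\Phi':=\big\{e\in\Phi\colon\ \Ex_\nu\langle x,e\rangle^2\leq2\tau,\ \
\Ex_\nu\langle\theta,e\rangle^2\leq2\lambda/q\big\},\qquad E:=({\rm span}\,\Phi')^\perp .
\]
With the weights $c_e$ given by Lemma \ref{lem:roots} for $\Phi$ we have
\[
\sum_{e\in\Phi\setminus\Phi'}c_e\leq
\sum_{e\in\Phi}c_e\Big(\frac{\langle\Sigma_1e,e\rangle}\tau+\frac q{2\lambda}\Ex_\nu\langle\theta,e\rangle^2\Big)\leq2q .
\]
Therefore
\[
\dim E=\tr P_E\leq d+\sum_{e\in\Phi}c_e|P_Ee|^2\leq d+2q\leq3q .
\]

Let $\delta$ be as in Lemma \ref{lem:key} and $\ell^2:=2\tau/\delta$. By \eqref{eq:contraq},
\[
\ell^2\,\frac{2\lambda}q\leq\frac{C\varepsilon^2}\delta\quad\mbox{ and }\quad
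\frac{\lambda\ell^2\Ex_\nu z}p=\frac{\lambda\ell^2}q\cdot\frac qpe^{-q/p}\leq\frac{C\varepsilon^2}\delta .
\]
So if $\varepsilon$ is a small enough multiple of $\delta$, then \eqref{eq:good} holds for all $e\in\Phi'$. By Lemma
\ref{lem:sym}, $u$ is invariant under $R_e$ for such $e$. In view of the definition of $\Phi'$ this implies
$R_e\Phi'=\Phi'$. Hence Lemma \ref{lem:roots} provides weights with $\sum_{e\in\Phi'}c_e'\,e\otimes e=P_{E^\perp}$.
The map $e\mapsto Q(\partial_eu)$ is a nonnegative quadratic form on $\er^n$. So Lemmas \ref{lem:sym} and
\ref{lem:bochner} give
\begin{equation}
\label{eq:flat}
\Ex_\nu|P_{E^\perp}\theta|^2\leq\frac p{K\lambda}\sum_{e\in\Phi'}c_e'Q(\partial_eu)
\leq\frac p{K\lambda}\sum_{i=1}^nQ(\partial_iu)\leq\frac{8\lambda}K .
\end{equation}

Now we transport $\nu$ to a measure of bounded density. By \eqref{eq:omegalambda} and \eqref{eq:contra},
$\sigma(p)+p/\omega(p)\leq3p/\sqrt\lambda$. Theorem \ref{thm:general} shows that the assumption of Lemma \ref{lem:H} ii)
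holds with $a=1/2$ and $t=3C_2p/\sqrt\lambda$. Since $H(\nu)\leq Cq$, there is a probability measure $\nu'\leq2\mu$
whose $W_2$-optimal coupling $(Y,Y')$ with $\nu$, $Y\sim\nu$, satisfies
\[
(\Ex|Y-Y'|^2)^{1/2}\leq Cq/\sqrt\lambda .
\]
Inside $E$ the displacement is much shorter. Indeed, Lemma \ref{lem:H} i), applied to $\nu$ and to $\nu'$ with $q$ in
place of $p$, and \eqref{eq:contraq} give
\[
(\Ex|P_E(Y-Y')|^2)^{1/2}\leq C\sigma(q)\leq C\varepsilon q/\sqrt\lambda .
\]
We use (T2) and split the inner product along $E^\perp$ and $E$. By Lemma \ref{lem:level} and \eqref{eq:flat},
\[
\frac q2\leq D(\nu\|\mu)-D(\nu'\|\mu)\leq r\,\Ex\langle\theta(Y),Y-Y'\rangle\leq C\big(K^{-1/2}+\varepsilon\big)q .
\]
This is false if $K$ is large and $\varepsilon$ is small. So \eqref{eq:contra} fails.

By \eqref{eq:omegalambda}, the choice of $p$ and \eqref{eq:growth},
\[
\omega(p_*)^2\geq\frac{\lambda(p_*)}4\geq\frac{\lambda(p)}8\geq\frac{\varepsilon^2p^2}{8\sigma(p)^2}
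\geq\frac{\varepsilon^2p_*^2}{32\sigma(p_*)^2}.
\]
This proves the theorem for regular measures.

For a general $X$ with a density, let $X_k$ be the vector $X+G/k$ conditioned on the ball $kB_2^n$, where $G$ is an
independent standard Gaussian vector. The laws of $X_k$ are regular and $\Gamma$-invariant, and they remain so after
centering. They converge to $\mu$ in total variation, and $\sigma_{X_k}\to\sigma_X$ pointwise. A function admissible
for $\omega_X(p)$ is admissible for $\omega_{X_k}(p/2)$ when $k$ is large. So for $p\geq2\max\{p_0,2d\}$,
\[
\omega_X(p)\geq\limsup_{k\to\infty}\omega_{X_k}(p/2)\geq\frac p{C\sigma_X(p)}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $X$ has a density and let $p':=\max\{p,C_3(d(X)+1)\}$, so that $p\leq p'\leq Cp$. By Theorem
\ref{thm:dirichlet} and \eqref{eq:growth}, $\sigma_X(p')+p'/\omega_X(p')\leq C\sigma_X(p)$. Both claims now follow from
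Theorem \ref{thm:general} applied with $p'$. If $X$ has no density, we apply the result to $X+\eta G$ and let
$\eta\to0$; in the second claim we use small neighbourhoods of compact subsets of $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
We use the following theorem of E.~Milman \cite[Theorem 1.1]{Mi2}. Let $\mu$ have a log-concave density and let $\rho$
be an increasing continuous function such that $\mu(A_{\rho(x)})\geq1-e^{-x}$ whenever $x\geq 0$ and $\mu(A)\geq1/2$.
Then for every Borel set $A$, with $v$ as in the statement,
\[
\mu^+(A)\geq\frac1C\min\Big\{\frac{v\log(1/v)}{\rho(\log(1/v))},\frac1{\rho(\log4)}\Big\}.
\]
By Theorem \ref{thm:main} we may take $\rho(x)=C_1\sigma_X(2+x)$. By \eqref{eq:growth}, the first term in the minimum
is then at most a constant multiple of the second.
\end{proof}

\end{document}
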